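\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Witten deformation for step functions,\\ intersection cohomology and analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
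\maketitle

\begin{abstract}
Let $f$ be a function on a closed triangulated $n$-manifold which is constant on each top simplex. We determine every eigenvalue of the Witten Laplacian of $f$, in every degree and for every flat bundle, up to a factor bounded independently of $f$ and of the index of the eigenvalue. In general the small eigenvalues are not given by the persistence barcode of $f$. They are given by an intersection cohomology over a valuation ring, in which the bars of middle degree are halved at every simplex of even codimension. We deduce a local formula, up to a bounded error, for the Ray--Singer metric of the discontinuous weight $e^{-2f}$. For a two-phase medium of contrast $\delta$, every eigenvalue has the order of $\delta^a$ with $a\in2^{-\lfloor n/2\rfloor}\Z$, and this denominator is attained in every dimension. For $n=2$ this is the square root known from the checkerboard.
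\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Witten's deformation \cite{W} replaces the Hermitian metric $h^F$ of a flat bundle by $e^{-2Tf}h^F$ and lets $T\to\infty$. For a Morse function $f$, the description of the small eigenvalues by Helffer and Sj\"ostrand \cite{HS} is a basic ingredient of the Bismut--Zhang theorem \cite{BZ} on the analytic torsion of Ray and Singer \cite{RS}. Le Peutrec, Nier and Viterbo showed that the small positive eigenvalues are $e^{-2T\ell+o(T)}$, where $\ell$ runs through the lengths of the finite bars in the persistent cohomology of $f$. They proved this Arrhenius law first for generic Morse functions \cite{LNV1}, and then for Lipschitz functions with finitely many critical values \cite{LNV2}.

Functions with jumps serve to cut a manifold into pieces. Vishik's moving boundary conditions \cite{V} are the transmission conditions of a weight that jumps across a hypersurface. Yan \cite{Y} used smooth jump functions to give a new proof of the gluing formula of Br\"uning and Ma \cite{BM}. Two of the main steps in \cite{Y} are a lower bound for the eigenvalues that is uniform in $T$, and a description of the small eigenvalues by the Mayer--Vietoris sequence. We ask what replaces these facts when the manifold is cut into many pieces, which meet along corners and carry unrelated values of $f$.

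The same operators describe composite media of high contrast. There, estimates independent of the contrast are known under quasi-monotonicity conditions on the weights \cite{PS,Hu}, and Chung, Jiang and Wang \cite{CJW} count the low modes of inclusions by Betti numbers. Corners are known to behave differently. A planar checkerboard with conductivities $1$ and $\delta$ has effective conductivity $\sqrt\delta$ \cite{K1,Dy}, and square roots persist for related periodic and random patterns \cite{K2,BG}. The exponent $1/2$ is not a difference of values of the corresponding function $f$, so no barcode of sublevel sets accounts for it. We know of no earlier general law that covers these examples. This paper proves one for all polyhedral decompositions, in all dimensions and degrees.

\subsection{The main theorems}\label{s:main}
Let $M$ be a closed PL manifold of dimension $n\ge1$ with a PL triangulation $K$. Let $g$ be a Riemannian metric which on each simplex is uniformly equivalent to a Euclidean one. For instance, $M$, $K$ and $g$ may be smooth. Let $F$ be a flat complex vector bundle with a continuous Hermitian metric $h^F$.

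A \emph{step function} is a function $f\ge0$ which is constant on the interior of each $n$-simplex. The sign condition is only a normalization. Let $d_f^*$ be the adjoint of $d$ for the norm
\[
\|\omega\|_f^2=\int_M|\omega|^2e^{-2f}\,d\mathrm{vol}.
\]
The Witten Laplacian is $\Delta_f=(d+d_f^*)^2$. For $0\le q\le n-1$, let $\lambda^q_1(f)\le\lambda_2^q(f)\le\cdots$ be the positive eigenvalues of $d_f^*d$ on $q$-forms. The $\lambda_j^q$ and the $\lambda_j^{q-1}$ make up the positive spectrum of $\Delta_f$ in degree $q$. Harmonic forms give a norm $|\cdot|_f$ on $H^q(M;F)$ and on its exterior powers.

Let $\Lambda$ be the ring of finite sums $\sum c_a\ep^a$, with $c_a\in\C$ and real $a\ge0$, localized at the ideal generated by the positive powers of $\ep$. It is a valuation ring. For a finitely presented $\Lambda$-module $H$, write
\begin{equation}\label{e:half}
H\cong\Lambda^b\oplus\bigoplus_j\Lambda/(\ep^{\ell_j}),\qquad
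\len H=\sum_j\ell_j,\qquad
H^{1/2}=\bigoplus_j(\ep^{\ell_j/2})/(\ep^{\ell_j}).
\end{equation}
The submodule $H^{1/2}\subset H$ does not depend on the decomposition.

For a simplex $\sigma$, let $f_-(\sigma)$ be the least value of $f$ on the $n$-simplices containing $\sigma$. The link $\lk\sigma$ inherits a step function and a trivial flat bundle. In Definition \ref{d:P} we construct a complex $\cP_f$ of sheaves of $\Lambda$-modules on $M$, with a morphism $F\otimes\Lambda\to\cP_f$. On a simplex $\sigma$ of codimension $0$ or $1$, its stalk is $F\otimes\ep^{-f_-(\sigma)}\Lambda$. On a simplex of codimension $k\ge2$,
\begin{equation}\label{e:stalk}
\cH^i(\cP_f)_\sigma=\begin{cases}
H^i(\lk\sigma;\cP_f),& i<k/2,\\
H^i(\lk\sigma;\cP_f)^{1/2},& i=k/2,\\
0,& i>k/2.
\end{cases}
\end{equation}
The cohomology of $\cP_f$ is computed from $K$, $F$ and $f$ by finite linear algebra.

Let $\ell^q_1(f)\ge\ell_2^q(f)\ge\cdots$ be the exponents \eqref{e:half} of $H^{q+1}(M;\cP_f)$, continued by zeros. For a subspace $E\subset H^q(M;F)$, put
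\begin{equation}\label{e:c}
c_f(E)=\len\operatorname{coker}\big(E\otimes\Lambda\to H^q(M;\cP_f)/\mathrm{torsion}\big).
\end{equation}
The substitution $\ep^a\mapsto\ep^{Ta}$ shows that $\ell_j^q(Tf)=T\ell_j^q(f)$ and $c_{Tf}=Tc_f$ for $T>0$.

\begin{thm}\label{t:main}
There is a constant $C=C(M,K,g,F,h^F)$ such that
\begin{equation}\label{e:main}
C^{-1}j^{2/n}e^{-2\ell_j^q(f)}\le\lambda_j^q(f)\le C\,j^{2/n}e^{-2\ell^q_j(f)}
\end{equation}
for all step functions $f$, all $q$ and all $j\ge1$. Moreover, for a subspace $E\subset H^q(M;F)$ and a nonzero $\xi\in\det E$, the quantity $\log|\xi|_f+c_f(E)$ is bounded independently of $f$.
\end{thm}

We turn to analytic torsion. Put
\[
\zeta_q(z)=\sum_j\lambda_j^q(f)^{-z},\qquad \log\mathcal T_f=\frac12\sum_q(-1)^{q+1}\zeta_q'(0).
\]
The Ray--Singer metric on $\det H(M;F)=\bigotimes_q(\det H^q(M;F))^{(-1)^q}$ is $\|\cdot\|_f^{\rm RS}=\mathcal T_f^{-1}|\cdot|_f$. Extend $f$ to all simplices by
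\[
\tilde f(\sigma)=f_-(\sigma)+\sum_{i\ge1}(-1)^i\len\cH^i(\cP_f)_\sigma,
\]
where $\cP_f$ is formed with the trivial line bundle. This number depends only on the star of $\sigma$ and the values of $f$ there.

\begin{thm}\label{t:torsion}
Suppose that $g$ is piecewise flat, that is, each simplex of $K$ is Euclidean, and that $h^F$ is parallel. Then each $\zeta_q$ continues holomorphically to $z=0$, and for each fixed nonzero $\xi\in\det H(M;F)$,
\begin{align}
\zeta_q'(0)&=2\sum_j\ell_j^q(f)+O(1),\label{e:det}\\
\log\|\xi\|_f^{\rm RS}&=-\rk(F)\sum_{\sigma\in K}(-1)^{\dim\sigma}\tilde f(\sigma)+O(1).\label{e:RS}
\end{align}
The errors are bounded independently of $f$.
\end{thm}

For smooth data, the anomaly formula of \cite{BZ} says that $f$ changes $\log\|\xi\|^{\rm RS}$ by $-\rk(F)\int_Mf\,e(TM)$, which vanishes in odd dimensions. Formula \eqref{e:RS} is its counterpart for step functions. It is nontrivial in odd dimensions too.

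The last result concerns two-phase media. If $f$ takes the values $0$ and $1$, then $Tf$ defines weights $1$ and $\delta=e^{-2T}$, and by \eqref{e:main} the eigenvalue $\lambda_j^q(Tf)$ has the order of $\delta^{\ell_j^q(f)}$.

\begin{thm}\label{t:dyadic}
If $f$ has integer values, all $\ell^q_j(f)$ and $c_f(E)$ belong to $2^{-\lfloor n/2\rfloor}\Z$. For each $n\ge2$, there is a $\{0,1\}$-valued step function on a triangulation of $S^n$ for which some $\ell^q_j(f)$ equals $2^{-\lfloor n/2\rfloor}$.
\end{thm}

\begin{rem}
Suppose that $f=0$ on $M_1$ and $f=1$ on $M_2$, where $M_1$ and $M_2$ meet along a locally flat hypersurface $Y$. Then no halving takes place. The positive $\ell_j^q(f)$ all equal $1$, and their number is the rank of $H^q(M_1;F)\to H^{q+1}(M_2,Y;F)$. This agrees with the count of small eigenvalues in \cite{Y}.
\end{rem}

\begin{rem}
Replacing $f$ by $f'$ changes $\log\lambda_j^q(Tf)$ by at most $4T\|f-f'\|_\infty$. Hence the exponents do not depend on the triangulation. If $f$ is a uniform limit of step functions $f_m$ on subdivisions of $K$, it also follows that $-(2T)^{-1}\log\lambda_j^q(Tf)$ converges, as $T\to\infty$, to $\lim_m\ell^q_j(f_m)$.

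We do not compute the bounded prefactors in \eqref{e:main}, or the bounded term in \eqref{e:RS}.
\end{rem}

\subsection{Main ideas}
We do not construct quasimodes. Given a sequence of step functions $f_m$, we consider all sequences of forms that are bounded in the graph norms of the $f_m$. After passing to an ultraproduct, these form a complex of sheaves over the valuation ring of bounded sequences of numbers. A small eigenvalue $\nu^2$ appears in its cohomology as a cyclic summand with annihilator $(\nu)$. Lipschitz cutoff functions act with bounds independent of the weight, so the sheaves are fine. The global spectral problem thus becomes a local one.

The local computation takes place on a cone of dimension $k$. Let $\alpha$ be a coexact unit eigenform of degree $k/2-1$ on the link, with a small eigenvalue $\nu^2$. Its constant extension to the cone has logarithmically divergent energy. The best extension is $r^\nu\alpha$, and its energy is $\nu$ instead of $\nu^2$. This causes the halving in \eqref{e:stalk}.

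This way of identifying an $L^2$ complex, by a cone formula and Deligne's construction, comes from the work of Cheeger \cite{C1} and of Goresky and MacPherson \cite{GM}. Torsion in the cohomology of links was studied by Goresky and Siegel \cite{GS}, and Friedman \cite{Fr} constructed Deligne sheaves which retain the torsion at chosen primes. Our truncation retains half of the torsion at a single prime, and the analysis forces this choice. For the dictionary between bars and torsion over a Novikov ring, see \cite{UZ}.

\subsection{Organization}
In \S\ref{s:prelim} we construct the algebraic and the analytic sheaves. In \S\ref{s:key} we state three intermediate results and deduce Theorem \ref{t:main}. They are proved in \S\ref{s:weyl}, \S\ref{s:cone} and \S\ref{s:transfer}. Theorem \ref{t:torsion} is proved in \S\ref{s:heat}, and Theorem \ref{t:dyadic} in \S\ref{s:two}.

\section{Preliminary}\label{s:prelim}

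\subsection{Conventions}
Constants never depend on the step function. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants, and we put $\nu_j^q=(\lambda_j^q)^{1/2}$. We identify $F$ with its sheaf of parallel sections. Cohomology with coefficients in a complex of sheaves means hypercohomology.

\subsection{Weighted $L^2$ forms}
For an open set $U$, let $\cD(U)$ be the complex of $L^2$ forms on $U$ whose distributional differential is in $L^2$. Only its norm depends on $f$. It is invariant under bi-Lipschitz maps. Its local version is a fine resolution of $F$, and on a closed manifold the Hodge decomposition holds with discrete spectrum; see \cite{Te}. Discreteness also follows from the proof in \S\ref{s:weyl}.

The numbers $1/\nu_j^q$ are the singular values of $d^{-1}\colon\operatorname{im}d\to L^2/\ker d$. A bounded change of $g$ or $h^F$ therefore changes all $\nu_j^q$ by bounded factors.

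A point in an open simplex of codimension $k$ has a neighborhood which is bi-Lipschitz to $B\times cL$. Here $B\subset\R^{n-k}$ is an open cube, $L$ is the link, and $cL$ is the open cone with metric $dr^2+r^2g_L$, $0\le r<1$. In this model $F$ is trivial, we may take $h^F$ constant, and $f$ is pulled back from $L$. For $k=1$, $cL$ is the interval $(-1,1)$, with a constant weight on each half.

\begin{lem}\label{l:product}
Let $I$ be a bounded open interval, and give $U\times I$ the weight pulled back by $\pi\colon U\times I\to U$. Then $\pi^*\colon\cD(U)\to\cD(U\times I)$ is a homotopy equivalence. It has a homotopy inverse and a homotopy with bounds independent of the weight.
\end{lem}
\begin{proof}
For $\omega=\omega_0(x)+dx\wedge\omega_1(x)$, let $A\omega$ be the mean of $\omega_0$ over $I$. Let $G\omega(x)$ be the mean over $x_0\in I$ of $\int_{x_0}^x\omega_1$. Then $A\pi^*=1$ and $1-\pi^*A=dG+Gd$. These operators act only in $x$, so their norms depend only on $I$.
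\end{proof}

\subsection{The intersection complex}
Let $V\supset\C$ be a valuation ring with $2$-divisible value group. Finitely presented $V$-modules form an abelian category. By the Smith normal form, each is $V^b\oplus\bigoplus V/(a_j)$, and $b$ and the nonunits $a_j\neq0$ are unique up to units and order.

For any $V$-module $H$, let $H^{1/2}$ be the submodule generated by
\[
\{ay:\ 0\ne a\in V,\ y\in H,\ a^2y=0\}.
\]
This is functorial in $H$, so it respects direct sums. It is zero for $H=V$. For $H=V/(c^2)$ it is $(c)/(c^2)$, because $c^2\mid a^2y$ implies $c^2\mid(ay)^2$, hence $c\mid ay$. So the definition agrees with \eqref{e:half}. For a sheaf it defines a subsheaf, stalk by stalk.

A \emph{weight} $w$ assigns a nonzero element of $V$ to each $n$-simplex. Let $\cS(V,w)\subset F\otimes\operatorname{Frac}V$ be the sheaf of sections $s$ such that $w(\sigma)s\in F\otimes V$ on the interior of each $n$-simplex $\sigma$. Let $U_k$ be the union of the open simplices of codimension at most $k$, and let $\iota_k\colon U_{k-1}\to U_k$ be the inclusion.

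For a complex of sheaves $\cC$, let $\tau_k\cC$ be the following subcomplex. It equals $\cC$ in degrees below $\lfloor k/2\rfloor$ and is zero in degrees above $\lfloor k/2\rfloor$. In degree $\lfloor k/2\rfloor$ it consists of all cocycles if $k$ is odd, and of the cocycles whose class lies in $\cH^{k/2}(\cC)^{1/2}$ if $k$ is even. The functor $\tau_k$ preserves quasi-isomorphisms.

\begin{defn}\label{d:P}
Put
\[
\cP(V,w)=\tau_nR\iota_{n*}\cdots\tau_2R\iota_{2*}\big(\cS(V,w)|_{U_1}\big),\qquad \cP_f=\cP(\Lambda,\ep^f).
\]
\end{defn}

\begin{lem}\label{l:P}
\begin{enumerate}
\item The stalks of $\cP(V,w)$ satisfy \eqref{e:stalk}, and $\cH^0(\cP(V,w))=\cS(V,w)$. If the weights are units, then $\cP(V,w)=F\otimes V$.
\item The stalks and the cohomology of $\cP(V,w)$ are computed by finite complexes of free $V$-modules, with ranks bounded in terms of $K$ and $\rk F$.
\item These complexes commute with extension of scalars along an inclusion $V\subset V'$ of valuation rings as above, and with ultraproducts.
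\end{enumerate}
\end{lem}
\begin{proof}
(1) The complex on $U_{k-1}$ has cohomology only in degrees below $k/2$, so $\tau_k$ does not change it there. Near a point of codimension $k$, it is pulled back from the link along $B\times(0,1)\times L\to L$. By homotopy invariance \cite[\S2.7]{KS}, the stalk of its direct image is the cohomology of $L$. This gives \eqref{e:stalk}. The other statements follow by induction, since $L$ is a connected sphere and $k-1\ge k/2$.

(2) Complexes whose cohomology is constant on open simplices correspond to diagrams $\sigma\mapsto\cC_\sigma$ on the poset of simplices \cite[\S8.1]{KS}. Cohomology over an open union $U$ of simplices is computed by the total complex of $\prod\cC_{\sigma_p}$, the product being over the chains $\sigma_0<\dots<\sigma_p$ in $U$. Applied to intersections with open stars, this also computes $R\iota_{k*}$. The truncation replaces one free module by a finitely generated submodule, which is free of no larger rank.

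(3) The ring $V'$ is torsion-free over $V$, hence flat. So kernels and cokernels commute with extension of scalars. They commute with ultraproducts because the matrices have bounded size. The Smith normal form shows that $H^{1/2}$ commutes with both operations.
\end{proof}

The inclusion $F\otimes V\subset\cS(V,w)$ gives the morphism $F\otimes V\to\cP(V,w)$ used in \S\ref{s:main}.

\subsection{Bounded sequences of forms}\label{s:ultra}
Fix a sequence $(f_m)$ of step functions and a nonprincipal ultrafilter on $\mathbb N$. Sequences are identified when they agree on a set in the ultrafilter. They are called \emph{bounded} when they are bounded on such a set. We write $[x_m]$ for the class of a sequence, and often omit the index $m$.

The bounded sequences of complex numbers form a valuation ring $\cO$ with divisible value group. Its units are the sequences that are bounded and bounded away from zero. Put $\mathbf f=[f_m]$. Then $e^{-\mathbf f}$ is a weight with values in $\cO$.

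Let $\cA(U)$ be the complex of $\cO$-modules formed by the classes $[\omega_m]$, with $\omega_m\in\cD(U)$ and $\|\omega_m\|_{f_m}+\|d\omega_m\|_{f_m}$ bounded. Let $\cL$ be the complex of sheaves associated with the presheaf $\cA$. Lipschitz functions act on each $\cL^q$, so these sheaves are fine. On a closed manifold $X$, compactness and a finite partition of unity give $\Gamma(X;\cL)=\cA(X)$. Hence
\begin{equation}\label{e:fine}
H^*(X;\cL)=H^*(\cA(X)).
\end{equation}
We use this for $X=M$ and for the links.

\section{Three Key Intermediate Results}\label{s:key}

\begin{thm}[Uniform Weyl bounds]\label{t:weyl}
For all step functions $f$, all $\mu\ge0$ and all $j\geq1$,
\[
\#\{i:\nu_i^q(f)\le\mu\}\le C(1+\mu)^n,\qquad \nu_j^q(f)\le Cj^{1/n}.
\]
\end{thm}

\begin{thm}[Identification of the sheaves]\label{t:sheaf}
For every sequence $(f_m)$ there is an isomorphism $\cL\cong\cP(\cO,e^{-\mathbf f})$ in the derived category. It commutes with the morphisms from $F\otimes\cO$.
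\end{thm}

In the next statement, $H(V,w)$ denotes either $H^q(M;\cP(V,w))$ or the cokernel in \eqref{e:c}, formed over $V$.

\begin{thm}[Change of valuation ring]\label{t:transfer}
Let $\ell_1(m)\ge\ell_2(m)\ge\cdots$ be the exponents of $H(\Lambda,\ep^{f_m})$. Then the torsion submodule of $H(\cO,e^{-\mathbf f})$ is $\bigoplus_j\cO/([e^{-\ell_j(m)}])$.
\end{thm}

The link with eigenvalues is the following consequence of Theorem \ref{t:weyl}. We call a family of complexes \emph{uniformly acyclic} if every closed $\omega$ equals $d\eta$ with $\|\eta\|\le C\|\omega\|$. This property passes to orthogonal sums, and the bounded sequences in such a family form an acyclic complex.

\begin{lem}\label{l:global}
On a closed manifold $X$, the module $H^{q}(\cA(X))$ is the direct sum of the free module of bounded sequences of harmonic $q$-forms and of
\[
\bigoplus_j\cO/\big([\min\{\nu_j^{q-1}(f_m),1\}]\big).
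\]
\end{lem}
\begin{proof}
The complex $\cD(X)$ is the orthogonal sum of the harmonic forms and of two-term complexes $d\alpha=\nu\beta$, where $\alpha,\beta$ are unit eigenforms. The terms with $\nu>1$ are uniformly acyclic. By Theorem \ref{t:weyl} the number of other terms is bounded, so in each degree it is constant on a set in the ultrafilter. Each of them gives the complex $\cO\xrightarrow{\nu}\cO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:weyl} and Lemma \ref{l:P}(2), there is an $N$, independent of $f$, such that $\nu^q_j(f)>1$ and $\ell_j^q(f)=0$ for $j>N$. For these $j$, Theorem \ref{t:weyl} gives \eqref{e:main}.

For $j\le N$ the numbers $\nu_j^q(f)$ are bounded, so it suffices to prove $\min\{\nu_j^q(f),1\}\asymp e^{-\ell_j^q(f)}$. If this fails, then for some $q$ and $j$ the ratio tends to $0$ or $\infty$ along a sequence $(f_m)$. By \eqref{e:fine} and Theorem \ref{t:sheaf},
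\[
H^{q+1}(\cA(M))\cong H^{q+1}(M;\cP(\cO,e^{-\mathbf f})).
\]
Lemma \ref{l:global} gives the elementary divisors of the left side, and Theorem \ref{t:transfer} gives those of the right side. By their uniqueness, the ratio is a unit of $\cO$. This is a contradiction.

For the last assertion, again let $(f_m)$ be any sequence. Since $f_m\ge0$, constant sequences map the de Rham resolution of $F$ into $\cL$. So the map $E\otimes\cO\to H^q(\cA(M))/\mathrm{torsion}$ sends a class to the sequence of its harmonic representatives. Write its matrix using a fixed basis of $E$ and orthonormal bases of harmonic forms. The product of its elementary divisors generates the ideal of maximal minors, which is $([|\xi|_{f_m}])$. By Theorems \ref{t:sheaf} and \ref{t:transfer}, this ideal is also $([e^{-c_{f_m}(E)}])$. We conclude as before.
\end{proof}

\section{Uniform Weyl Bounds}\label{s:weyl}

\subsection{One-dimensional models}
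Let $L$ be a link of dimension $k-1\ge1$. It is bi-Lipschitz to a round sphere. Its weighted $L^2$ forms have an orthonormal basis consisting of harmonic forms $h$ and of pairs $(\alpha,\beta)$ with $d\alpha=\nu\beta$, $d_f^*\beta=\nu\alpha$ and $\nu>0$. Let $q$ be the degree of $h$ or of $\alpha$, and put
\[
s=k-1-2q,\qquad L^2_s=L^2((0,1),r^s\,dr).
\]

The apex of $cL$ has capacity zero. So $\cD(cL)$ consists of the $L^2$ forms whose differential on $(0,1)\times L$ is in $L^2$. Test the equation $d\omega=\eta$ against the basis forms multiplied by compactly supported functions of $r$. As in \cite{C1,C2}, this exhibits $\cD(cL)$ as the orthogonal sum of the following complexes, with their maximal domains:
\begin{align*}
\cC(h):\quad&d(uh)=u'\,dr\wedge h;\\
\cC(\alpha):\quad&d(u\alpha)=\nu u\beta+u'\,dr\wedge\alpha,\qquad
d(v\beta+y\,dr\wedge\alpha)=(v'-\nu y)\,dr\wedge\beta.
\end{align*}
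The coefficients of $h$, $dr\wedge h$, $\alpha$ and $dr\wedge\alpha$ have the norm of $L^2_s$. Those of $\beta$ and $dr\wedge\beta$ have the norm of $L^2_{s-2}$. The step function now enters only through $\nu$.

We use the Hardy operators
\[
J^+y(r)=-\int_r^1y\quad\text{on }L^2_s\ (s>-1),\qquad
J^-y(r)=\int_0^ry\quad\text{on }L^2_s\ (s<1).
\]
In these ranges they are Hilbert--Schmidt. Their singular values are reciprocals of zeros of Bessel functions, so the $i$-th one is $O(1/i)$. Only finitely many integers $s$ occur.

\begin{lem}\label{l:ode}
\begin{enumerate}
\item In the top degree of $\cC(h)$ or $\cC(\alpha)$, every form has a primitive obtained by applying $J^+$ or $J^-$ to its coefficient.
\item In $\cC(\alpha)$, the map $d$ is injective in degree $q$, and every closed $\omega$ has a primitive of norm at most $\|\omega\|/\nu$.
\item Let $u\alpha\in\cC(\alpha)$. If $s\le0$, then $u=J^-u'$. If $s\ge1$ and $u(1)=0$, then $u=J^+u'$.
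\item The closed $q$-forms in $\cC(h)$ are the constant multiples of $h$ if $q<k/2$, and zero otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because one of $J^\pm$ is defined for each exponent.

For (2), injectivity follows from $\nu>0$. A closed form $v\beta+y\,dr\wedge\alpha$ equals $d(\nu^{-1}v\alpha)$, and $z\,dr\wedge\beta=d(-\nu^{-1}z\,dr\wedge\alpha)$. Now use $r^s\le r^{s-2}$.

For (3), let $s\le0$. Then $u'\in L^2_s\subset L^1$, so $u(0)$ exists. It is zero, because $\nu u\in L^2_{s-2}$. The case $s\ge1$ is clear.

Part (4) says that $1\in L^2_s$ exactly when $s>-1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:weyl}}
For the second inequality, we may assume that $g$ is Euclidean and $h^F$ is parallel on a cube inside one $n$-simplex. Place in this cube $j$ disjoint copies, scaled by a factor $\asymp j^{-1/n}$, of a fixed nonzero $q$-form $d^*\eta$ with $\eta$ compactly supported. The weight is constant on the cube, so these forms are orthogonal to $\ker d$. The min-max principle gives the bound.

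We prove the first inequality by induction on $n$. We first claim that it holds for the singular values of $d$ on $\cD(cL)$, where $L$ is the link of a vertex. For $n=1$ this follows by taking primitives from the midpoint of $(-1,1)$.

Let $n\ge2$. By Lemma \ref{l:ode}(1) and (3), in each degree of each summand a Hardy operator provides primitives on a subspace of codimension at most one of the exact forms. So each summand has at most $C(1+\mu)$ positive singular values in $(0,\mu]$. By Lemma \ref{l:ode}(2), $\cC(\alpha)$ has none if $\nu>\mu$. By induction, at most $C(1+\mu)^{n-1}$ summands remain. This proves the claim. The cohomology of $\cD(cL)$ has bounded dimension by Lemma \ref{l:ode}.

Identify the open star of a vertex $v$ with $cL$. Let $G_v$ invert $d$ on the part with singular values greater than $1$, and vanish on its orthogonal complement. Let $\Pi_v$ project onto the harmonic forms and the part with singular values at most $1$. For closed $\omega$ we have $\omega=dG_v\omega+\Pi_v\omega$ on the star.

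Choose a Lipschitz partition of unity $(\chi_v)$ with compact supports in the open stars. For closed $\omega$ on $M$,
\[
\omega=dG\omega+\Pi\omega,\qquad G=\sum_v\chi_vG_v,\qquad \Pi=\sum_v(\chi_v\Pi_v-d\chi_v\wedge G_v).
\]
By the claim, the $j$-th singular values of $G$ and $\Pi$ are at most $Cj^{-1/n}$.

Suppose that the closed forms in the spectral subspace of $\Delta_f$ for $[0,\mu^2]$ span a space of dimension at least $2j-1$. This space then contains a unit form $\omega$ with $\|G\omega\|_f,\|\Pi\omega\|_f\le Cj^{-1/n}$. Therefore
\[
1=\langle G\omega,d_f^*\omega\rangle_f+\langle\Pi\omega,\omega\rangle_f\le C(1+\mu)j^{-1/n},
\]
and $j\le C^n(1+\mu)^n$.\qed

\section{The Cone Formula}\label{s:cone}

\subsection{Halving at a cone point}
Let $L$ be a link of dimension $k-1\ge1$. Let $A\colon\cA(cL)\to\cA(L)$ be the mean of the tangential part over $1/2<r<1$. This is a chain map.

\begin{prop}\label{p:cone}
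The map $A$ is an isomorphism on $H^i$ for $i<k/2$. For $i=k/2$ it is injective, with image $H^i(\cA(L))^{1/2}$. For $i>k/2$ we have $H^i(\cA(cL))=0$.
\end{prop}
\begin{proof}
By Lemma \ref{l:ode}, the summands $\cC(\alpha)$ with $\nu>1$ or $s\le0$ are uniformly acyclic, so their sum contributes nothing. The condition $s\le0$ means $q+1>k/2$.

The number of remaining summands is bounded, by Theorem \ref{t:weyl} for $L$. The map $A$ respects the decomposition in Lemma \ref{l:global}, so we may treat these summands one at a time. By Lemma \ref{l:ode}(1) and (4), $\cC(h)$ contributes $\cO h$ if $q<k/2$, and nothing otherwise. Also $Ah=h$.

It remains to treat $\cC(\alpha)$ with $\nu\le1$ and $s\ge1$. Only degree $q+1$ can contribute. Put
\[
a=\alpha\quad(s\ge2),\qquad a=r^\nu\alpha\quad(s=1).
\]
Then $\|a\|\asymp1$. For $s\ge2$ we have $\|da\|\asymp\nu$, whereas for $s=1$,
\begin{equation}\label{e:sqrt}
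\|da\|^2=2\nu^2\int_0^1r^{2\nu-1}\,dr=\nu.
\end{equation}

A closed form of degree $q+1$ is $\omega=d(u\alpha)$. Write $u\alpha=u(1)a+u_0\alpha$, so that $u_0(1)=0$. We claim that
\begin{equation}\label{e:split}
\|u(1)\,da\|\le C\|\omega\|.
\end{equation}
For $s\ge2$, the trace inequality on $(1/2,1)$ gives
\[
\nu|u(1)|\le C\big(\|\nu u\|_{L^2_{s-2}}+\nu\|u'\|_{L^2_s}\big)\le C'\|\omega\|.
\]
For $s=1$, the forms $da$ and $d(u_0\alpha)$ are orthogonal. Indeed, their inner product is
\[
\int_0^1\big(\nu^2r^{\nu-1}u_0+\nu r^\nu u_0'\big)\,dr=\nu\,\big[r^\nu u_0\big]_0^1.
\]
The limit at $0$ exists because the integral converges, and it vanishes because $r^\nu u_0\in L^2(dr/r)$. This proves \eqref{e:split}.

Now let $\omega$ be a bounded sequence. By \eqref{e:split}, the sequences $u(1)\,da$ and $d(u_0\alpha)$ are bounded. By Lemma \ref{l:ode}(3), so is $u_0\alpha$. Hence the cohomology is generated over $\cO$ by $da/\|da\|$. Since $d$ is injective in degree $q$, a multiple $c\,da$ has a bounded primitive exactly when $c\in\cO$. So the cohomology is $\cO/(\|da\|)$.

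The corresponding summand of $H^{q+1}(\cA(L))$ is $\cO/(\nu)$, generated by $\beta$. The map $A$ sends $da/\|da\|$ to a unit times $(\nu/\|da\|)\beta$. For $s\ge2$, that is, $q+1<k/2$, this is an isomorphism. For $s=1$, that is, $q+1=k/2$, it is by \eqref{e:sqrt} the injection
\[
\cO/(\sqrt\nu)\xrightarrow{\ \sqrt\nu\ }\cO/(\nu),
\]
whose image is $(\cO/(\nu))^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sheaf}}
Write $\cS$ and $\cP$ for the objects attached to $(\cO,e^{-\mathbf f})$. We construct the isomorphism on $U_k$ by induction on $k$.

On $U_1$, Lemma \ref{l:product} reduces the local cohomology of $\cL$ to that of a point or of $(-1,1)$. On the interval, the primitive from the midpoint is bounded independently of the two weights. A sequence of parallel sections $s$ is bounded exactly when $e^{-\mathbf f(\sigma)}s$ is bounded for each adjacent $n$-simplex $\sigma$. So the inclusion $\cS\to\cL$ is a quasi-isomorphism on $U_1$.

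Let $k\ge2$, and suppose that $\cL\cong\cP$ on $U_{k-1}$. Since $\cL$ is fine, $R\iota_{k*}\iota_k^*\cL$ is represented by $\iota_{k*}\iota_k^*\cL$. Let $x$ lie in a simplex of codimension $k$, with a model neighborhood $B\times cL$.

Let $\pi\colon B\times(0,1)\times L\to L$ be the projection. By Lemma \ref{l:product}, the map $\pi^{-1}\cL\to\cL$ is a quasi-isomorphism on stalks. Homotopy invariance and \eqref{e:fine} give
\[
\cH^i(\iota_{k*}\iota_k^*\cL)_x=H^i(B\times(0,1)\times L;\cL)=H^i(\cA(L)).
\]
These identifications commute with restriction to subintervals of $(0,1)$. Over $1/2<r<1$, a closed bounded sequence $\omega$ is cohomologous to $\pi^*A\omega$. Thus the restriction map from $H^i(\cA(B\times cL))=H^i(\cA(cL))$ to this stalk is the map $A$ of Proposition \ref{p:cone}.

The same holds for all the dilated model neighborhoods, which form a basis at $x$. Passing to the limit, we see that $\cH^i(\cL)_x=0$ for $i>k/2$. We also see that $\cH^i(\cL)_x$ maps isomorphically onto $\cH^i(\iota_{k*}\iota_k^*\cL)_x$ for $i<k/2$, and onto $\cH^i(\iota_{k*}\iota_k^*\cL)_x^{1/2}$ for $i=k/2$. So on $U_k$ we have quasi-isomorphisms
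\[
\cL\longleftarrow\tau_{\le\lfloor k/2\rfloor}\cL\longrightarrow\tau_k\,\iota_{k*}\iota_k^*\cL,
\]
where $\tau_\le$ is the ordinary truncation. By induction, the right side is $\cP|_{U_k}$.

Finally, a morphism from the sheaf $F\otimes\cO$ to $\cP$ is the same as a morphism to $\cH^0(\cP)=\cS$. It is determined by its restriction to the dense set $U_1$, where the required compatibility holds by construction.\qed

\section{Change of Valuation Ring}\label{s:transfer}
For $f_m=mf$, Theorem \ref{t:transfer} follows from Lemma \ref{l:P}(3) and the embedding $\Lambda\to\cO$, $\ep^a\mapsto[e^{-ma}]$. Uniformity in $f$ requires arbitrary sequences, and for these we use a common subring.

\begin{proof}[Proof of Theorem \ref{t:transfer}]
The values of $\mathbf f$ span a finite-dimensional $\mathbb Q$-subspace of the ultrapower of $\R$. Let $\Gamma$ be a complement in it to the bounded elements. Then $\mathbf f=\mathbf f_0+\mathbf f_1$, where $\mathbf f_0$ has values in $\Gamma$ and $\mathbf f_1$ is bounded. The nonzero elements of $\Gamma$ are unbounded, so $\mathbf f_0\ge0$.

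Let $V$ be defined like $\Lambda$, with exponents in the ordered group $\Gamma$. Let $\Lambda^*$ be the ultrapower of $\Lambda$, and put $V'=\Lambda^*[\ep^{-1}]$. This is a valuation ring in which $\ep^\gamma$ is a unit exactly when $\gamma$ is bounded. There are homomorphisms
\[
V\to\cO,\quad\ep^\gamma\mapsto e^{-\gamma},\qquad\qquad V\to V',\quad \ep^\gamma\mapsto\ep^\gamma.
\]
They are well defined because sums with nonzero constant term go to units. They are injective because every nonzero element of $V$ is a monomial times a unit. The weight $\ep^{\mathbf f_0}$ goes, up to units, to $e^{-\mathbf f}$ and to $\ep^{\mathbf f}$.

Let $\gamma_1\ge\gamma_2\ge\cdots$ be the exponents of $H(V,\ep^{\mathbf f_0})$, continued by zeros. By Lemma \ref{l:P}(3), the module $H(\cO,e^{-\mathbf f})$ has elementary divisors $e^{-\gamma_j}$, and $H(V',\ep^{\mathbf f})$ has elementary divisors $\ep^{\gamma_j}$.

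By the same lemma, $H(V',\ep^{\mathbf f})$ is also the ultraproduct of the modules $H(\Lambda,\ep^{f_m})$, tensored with $V'$. So its elementary divisors are the $\ep^{[\ell_j(m)]}$. Hence each $\gamma_j-[\ell_j(m)]$ is bounded, and $e^{-\gamma_j}$ equals $[e^{-\ell_j(m)}]$ up to a unit of $\cO$.
\end{proof}

\section{Heat Trace and Analytic Torsion}\label{s:heat}
In this section $g$ is piecewise flat and $h^F$ is parallel. Put $D=d+d_f^*$, and let $\Tr_p$ be the trace on $p$-forms.

\subsection{Small time contributions}
For constant $f$, the form of the heat expansion below is due to Cheeger \cite{C2}. We need it with bounds independent of $f$.

Multiplication by a bounded Lipschitz function $\chi$ preserves the domain of $D$, and $\|[D,\chi]\|\le\|d\chi\|_\infty$. By the usual energy estimate, $e^{iuD}$ has propagation speed at most one. Let $\Phi$ be an even Schwartz function with $\operatorname{supp}\hat\Phi\subset[-\rho,\rho]$. For a Borel set $\Omega$, the operator $1_\Omega\Phi(D)1_\Omega$ then depends only on the metric and the weight near the closed $\rho$-neighborhood of $\Omega$.

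\begin{lem}\label{l:poly}
There is a $C_0=C_0(K,g)$ such that, for $R>C_0\rho$, the function $R\mapsto\Tr_p\Phi(D/R)$ is a polynomial of degree at most $n$.
\end{lem}
\begin{proof}
Dilating $M$ by $R$ replaces $D$ by $D/R$. On the dilated manifold, let $y_v$ be $R$ times the barycentric coordinate of the vertex $v$. These functions are $C_1$-Lipschitz, with $C_1$ independent of $R$. Put $\kappa=(C_1+1)\rho$, and let $R>(n+1)\kappa$. Then the sets
\[
\Omega_\sigma=\{y_v>\kappa\text{ for }v\in\sigma,\quad y_v\le\kappa\text{ for }v\notin\sigma\},\qquad\sigma\in K,
\]
partition the manifold.

The closed $\rho$-neighborhood of $\Omega_\sigma$ lies in the open star of $\sigma$. This star is isometric to an open subset of $\R^{\dim\sigma}\times N_\sigma$, where $N_\sigma$ is the infinite normal cone. The model and its weight do not depend on $R$. On the model, the measure $\Omega\mapsto\Tr_p(1_\Omega\Phi(D)1_\Omega)$ is locally finite, since bounded regions embed in large dilates of $M$. It is invariant under translations, so it is the product of Lebesgue measure and a measure $m_\sigma$ on $N_\sigma$.

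The $y_v$ with $v\notin\sigma$ are functions on $N_\sigma$. The set $\Omega_\sigma$ fibres over the compact set where they are at most $\kappa$. Each fibre is a simplex of volume
\[
c_\sigma\Big(R-\sum_{v\notin\sigma}y_v-(\dim\sigma+1)\kappa\Big)^{\dim\sigma},
\]
and the expression in parentheses is positive. Integrating against $m_\sigma$ and summing over $\sigma$ gives a polynomial in $R$.
\end{proof}

\begin{lem}\label{l:heat}
For $0<t\le1$ we have $\Tr_pe^{-t\Delta_f}=\sum_{i=0}^na_it^{-i/2}+O(t)$. The coefficients $a_i$ and the constant in the remainder are bounded independently of $f$.
\end{lem}
\begin{proof}
Let $\Psi(x)=e^{-x^2}$ and $\psi(R)=\Tr_p\Psi(D/R)$. By Theorem \ref{t:weyl}, every even Schwartz function $\Phi$ satisfies
\begin{equation}\label{e:schwartz}
|\Tr_p\Phi(D/R)|\le CR^n\sup_x(1+|x|)^{n+1}|\Phi(x)|,\qquad R\ge1.
\end{equation}
Given $R_0\ge1$, cut off $\hat\Psi$ smoothly at the scale $\rho=R_0/(2C_0)$. This gives a function $\Phi$ as in Lemma \ref{l:poly}, such that every Schwartz seminorm of $\Psi-\Phi$ is $O(R_0^{-\infty})$.

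The contribution of $\Phi$ to $\psi^{(n+1)}(R_0)$ is zero. Apply \eqref{e:schwartz} to the functions $x^i(\Psi-\Phi)^{(i)}(x)$ with $i\le n+1$. We obtain $\psi^{(n+1)}(R_0)=O(R_0^{-\infty})$, uniformly in $f$.

Integrating $n+1$ times from infinity shows that $\psi$ is a polynomial of degree at most $n$, plus a uniform $O(R^{-2})$. By \eqref{e:schwartz}, the polynomial is uniformly bounded on $[1,2]$, so its coefficients are uniformly bounded. Now put $R=t^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:torsion}}
Let $\theta_q(t)=\sum_je^{-t\lambda^q_j(f)}$. This is an alternating sum of the functions $\Tr_pe^{-t\Delta_f}-\dim H^p(M;F)$ with $p\le q$. So it has an expansion as in Lemma \ref{l:heat}. The Mellin transform shows that $\zeta_q$ is holomorphic at $0$, and that
\[
\zeta_q'(0)=\int_1^\infty\theta_q(t)\,\frac{dt}t+O(1).
\]
We have $\int_1^\infty e^{-t\lambda}\,dt/t=\max\{-\log\lambda,0\}+O(e^{-\lambda})$. Theorems \ref{t:main} and \ref{t:weyl} now give \eqref{e:det}. Together with the last assertion of Theorem \ref{t:main}, this yields
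\begin{equation}\label{e:sum}
\log\|\xi\|_f^{\rm RS}=-\sum_q(-1)^q\Big(\len H^q(M;\cP_f)+c_f\big(H^q(M;F)\big)\Big)+O(1).
\end{equation}

Let $\mathcal Q$ be the cone of $F\otimes\Lambda\to\cP_f$. By Lemma \ref{l:P}, this morphism becomes an isomorphism over $\operatorname{Frac}\Lambda$. So the stalks and the cohomology of $\mathcal Q$ are torsion, and the long exact sequence breaks into
\[
0\to H^q(M;F)\otimes\Lambda\to H^q(M;\cP_f)\to H^q(M;\mathcal Q)\to0.
\]
Length is additive on finitely presented torsion modules. Hence the term in parentheses in \eqref{e:sum} equals $\len H^q(M;\mathcal Q)$. Filtering $M$ by its skeleta gives
\[
\sum_q(-1)^q\len H^q(M;\mathcal Q)=\sum_\sigma(-1)^{\dim\sigma}\sum_i(-1)^i\len\cH^i(\mathcal Q)_\sigma.
\]
Here $\cH^0(\mathcal Q)_\sigma\cong(\ep^{-f_-(\sigma)}\Lambda/\Lambda)^{\rk F}$, and $\cH^i(\mathcal Q)=\cH^i(\cP_f)$ for $i\ge1$. The inner sum is therefore $\rk(F)\tilde f(\sigma)$. This proves \eqref{e:RS}.\qed

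\section{Proof of Theorem \ref{t:dyadic}}\label{s:two}
Let $f$ have integer values. Then $\cS(\Lambda,\ep^f)$ is defined over the subring of $\Lambda$ with exponents in $\Z$. Direct images and the truncations with odd $k$ introduce no new exponents. A truncation with even $k$ at most doubles the denominators. There are $\lfloor n/2\rfloor$ of these, which proves the first assertion.

For the examples we use the sequence $(Tf)_{T\in\mathbb N}$, and write $\ep=[e^{-T}]\in\cO$. By Theorems \ref{t:sheaf} and \ref{t:transfer}, it suffices to find a summand $\cO/(\ep^{2^{-\lfloor n/2\rfloor}})$ in $H^*(S^n;\cL)$. We alternate two operations on $\{0,1\}$-valued step functions.

\emph{Suspension.} Extend a step function on $S^{2m-1}$ conically to both halves of the suspension $S^{2m}$. By Proposition \ref{p:cone}, each open cone has the same $H^{m-1}$ as $S^{2m-1}$, and its $H^m$ is $H^m(S^{2m-1};\cL)^{1/2}$. The Mayer--Vietoris sequence gives
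\begin{equation}\label{e:susp}
H^m(S^{2m};\cL)\cong H^m(S^{2m-1};\cL)^{1/2}.
\end{equation}

\emph{Spinning.} The complex $\cL$ is contained in the complex attached to the constant function $1$, which resolves the constant sheaf $\ep^{-1}\cO$. Let $\mathcal Z$ be the cone of this inclusion. Its cohomology sheaves are supported in the closure of $\{f=0\}$. On $S^k$ we have
\begin{equation}\label{e:Z}
H^i(S^k;\cL)\cong H^{i-1}(S^k;\mathcal Z),\qquad 2\le i\le k-1.
\end{equation}
Suppose that $f$ takes the value $1$ somewhere. Then the closure of $\{f=0\}$ lies in the interior of a PL ball $B^k\subset S^k$. Embed $B^k\times S^1$ in $S^{k+1}$, pull $f$ back to it, and extend by $1$. By Lemma \ref{l:product}, the new complex $\mathcal Z'$ is the pullback of $\mathcal Z$. So
\begin{equation}\label{e:spin}
H^i(S^{k+1};\mathcal Z')\cong H^i(S^k;\mathcal Z)\oplus H^{i-1}(S^k;\mathcal Z).
\end{equation}

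We start on $S^2$, with $f=0$ on two triangles that meet only at a vertex $x$, and $f=1$ elsewhere. On the two closed triangles with $x$ removed, $\mathcal Z$ is the constant sheaf $\ep^{-1}\cO/\cO$. On the link of $x$ we have $H^0(\mathcal Z)=(\ep^{-1}\cO/\cO)^2$, and its quotient by the diagonal is the torsion of $H^1(\lk x;\cL)$. By Proposition \ref{p:cone}, the stalk $\cH^0(\mathcal Z)_x$ is the preimage of $H^1(\lk x;\cL)^{1/2}$. Hence
\[
H^0(S^2;\mathcal Z)=\{(a,b)\in(\ep^{-1}\cO/\cO)^2:\ a-b\in\ep^{-1/2}\cO/\cO\}\cong\cO/(\ep)\oplus\cO/(\ep^{1/2}).
\]
Its quotient by the diagonal is $H^1(S^2;\cL)\cong\cO/(\ep^{1/2})$. This settles $n=2$. By \eqref{e:spin} and \eqref{e:Z}, spinning gives a summand $\cO/(\ep^{1/2})$ in $H^2(S^3;\cL)$.

Now let $m\ge2$, and suppose that $H^m(S^{2m-1};\cL)$ has a summand $\cO/(\ep^{2^{1-m}})$. By \eqref{e:susp}, suspension gives a summand $\cO/(\ep^{2^{-m}})$ in $H^m(S^{2m};\cL)$. By \eqref{e:Z} and \eqref{e:spin}, spinning gives the same summand in $H^{m+1}(S^{2m+1};\cL)$. The theorem follows by induction.\qed

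\end{document}
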